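\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sO}{\mathcal O}
\newcommand{\fB}{\mathfrak B}
\newcommand{\bN}{\mathbf N}
\newcommand{\Kr}{\mathrm{Kr}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\dd}{\mathrm d}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\PI}{\mathrm{PI}}
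\newcommand{\BPS}{\mathrm{BPS}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\hat}{\widehat}

\title[Complete stabilizer reduction and BPS invariants]{Complete stabilizer reduction for moduli of sheaves and a virtual cycle for BPS invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We replace the moduli stack of semistable sheaves on a smooth projective variety by a canonical derived scheme with projective truncation, without changing the moduli space of stable sheaves. The construction takes one step and works in positive and mixed characteristic. Following Seshadri and Nori, it parametrizes sheaves whose endomorphism algebra is a limit of matrix algebras.

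For surfaces and Fano threefolds we obtain virtual classes with integer coefficients in the presence of strictly semistable sheaves, compatible with specialization to any characteristic. For a generically polarized complex Calabi--Yau threefold we construct an integral virtual zero-cycle on the same scheme and prove that its degree is the BPS invariant of Joyce--Song and Kontsevich--Soibelman. BPS invariants are therefore virtual counts of points on projective schemes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Background}
When every semistable sheaf of class $\alpha$ on a Calabi--Yau threefold is stable, the Donaldson--Thomas invariant is the degree of a virtual cycle on a projective scheme \cite{Thomas}. Otherwise the moduli problem is an Artin stack. Joyce--Song \cite{JS} and Kontsevich--Soibelman \cite{KS} attached to it a rational number $\DT^\alpha$, and defined BPS invariants by
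\begin{equation}\label{eq:bps}
\DT^\alpha=\sum_{k\mid\alpha}\frac1{k^2}\,\BPS^{\alpha/k}.
\end{equation}
They conjectured that these are integers for generic stability. This is now a consequence of cohomological integrality \cite{DM,Toda,BDIKP}, which interprets them as Euler characteristics of perverse sheaves. It does not produce a moduli scheme whose points they count.

A geometric approach is to remove the stabilizers. Kirwan \cite{Kirwan} showed how to make them finite by blowing up, and Edidin--Rydh \cite{ER} treated all stacks with good moduli spaces and stable points. Kiem--Li--Savvas \cite{KLS,Sav} found a version that preserves virtual cycles, and Hekking--Rydh--Savvas \cite{HRS} explained it in terms of derived blow-ups. The output is a Deligne--Mumford stack over $\CC$, whose invariants are a priori rational. The invariants of surfaces defined by Mochizuki \cite{Mochizuki} and Joyce \cite{Joyce} are rational as well.

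The extension of derived stabilizer reduction to positive and mixed characteristic is proposed in \cite{HRS}. For sheaves there is an immediate obstacle: the stabilizer $\mathrm{GL}_r$ of $E^{\oplus r}$ is no longer linearly reductive.

\subsection*{Complete stabilizer reduction: statement of results}
We remove the stabilizers altogether, by a method that does not use linear reductivity. Fix a Hilbert polynomial $P$, take $n\gg0$ and put $d=P(n)$. To a stable sheaf $E$ associate
\[
\sF=E\otimes H^0(E(n))^\vee,\qquad v=\mathrm{id}\in H^0(\sF(n)).
\]
Then $(\sF,v)$ is a stable pair in the sense of Joyce--Song, and $\End(\sF)$ is a matrix algebra acting freely on $H^0(\sF(n))$ with generator $v$. We compactify by allowing this algebra to degenerate. Its degenerations form a stack $\fB_d$, flat over $\ZZ$.

\begin{theorem*}[Theorem \ref{thm:N}]
Let $X$ be smooth and projective over an algebraically closed field, or over a complete discrete valuation ring with algebraically closed residue field. There is a derived scheme $\bN$ over $\fB_d$, defined by a moduli problem, with the following properties.
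\begin{enumerate}
\item Its truncation $N$ is projective, and its formation commutes with base change.
\item The moduli space of stable sheaves with Hilbert polynomial $P$ is open in $N$. It equals $N$ if there are no strictly semistable sheaves.
\item The derived scheme $\bN$ does not depend on $n$.
\end{enumerate}
\end{theorem*}

The idea of using limits of matrix algebras is due to Seshadri, for vector bundles on curves, and to Nori, for modules over a free algebra \cite{Seshadri}. Their aim was desingularization, which succeeds in rank two and fails in higher rank \cite{LR}. Our starting point is that these singularities do no harm to enumerative geometry. They all come from $\fB_d$, and a virtual class only requires this base to be pure-dimensional.

\subsection*{Quasi-smoothness and integral invariants of Donaldson type}
The obstruction theory of $\bN$ relative to $\fB_d$ is no longer than that of the original stack.

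\begin{theorem*}[Theorem \ref{thm:qs}]
For sheaves on surfaces, and for sheaves of positive dimension on Fano threefolds, $\bN\to\fB_d$ is quasi-smooth. Each numerical class $\alpha$ has a canonical virtual class with integer coefficients, of dimension $1-\chi(\alpha,\alpha)$. It is compatible with specialization, including from characteristic zero to characteristic $p$.
\end{theorem*}

\subsection*{Calabi--Yau threefolds and BPS invariants}
On a Calabi--Yau threefold there is a higher obstruction space. At a point with algebra $A$ it is $A/[A,A]$, whose dimension jumps. Since it depends only on $A$, the jumping can be controlled once and for all by a blow-up that is built into $\fB_d$. This leads to our main result.

\begin{theorem*}[Theorems \ref{thm:cycle} and \ref{thm:bps}]
Let $X$ be a smooth complex projective threefold with $K_X\cong\sO_X$ and $H^1(\sO_X)=0$, with a polarization that is generic for $\alpha$. The projective scheme $N_\alpha$ carries a virtual cycle $[N_\alpha]^\vir\in A_0(N_\alpha)$ with integer coefficients, and
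\[
\BPS^\alpha=\deg\,[N_\alpha]^\vir .
\]
\end{theorem*}

In particular we obtain a proof of the integrality conjecture \cite[Conj.~6.12]{JS} for these invariants that uses no perverse sheaves, mixed Hodge theory or orientation data.

To prove the theorem we refine both sides to cycles in a cotangent bundle, where they can be compared locally. Locally the moduli problem is given by a quiver with potential. Both cycles depend on the potential through the same limiting process, and this reduces the comparison to nondegenerate quadratic potentials. In that case the category is semisimple, and both sides count its simple objects.

The use of conic cycles comes from Behrend \cite{Behrend}, and the limiting process from Ginsburg \cite{Ginsburg}. The principle that BPS numbers count the simple modules of a semisimple deformation appears for flopping curves in work of Hua--Toda \cite{HT}.

\subsection*{Scope and future directions}
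Our construction uses the linear structure of sheaves. Unlike that of \cite{HRS}, it does not apply to arbitrary Artin stacks, and $N$ has in general no morphism to the original stack. The Calabi--Yau theorem is proved only over $\CC$ and for generic polarizations. Characteristic zero is essential to our proofs of Proposition \ref{prop:darboux} and Lemma \ref{lem:isotropic}. For surfaces, we do not compare our classes with those of \cite{Mochizuki,Joyce,HRS}.

\subsection*{Layout of the paper}
In \S\ref{sec:rec} we recall the passage from sheaves to Kronecker modules. The scheme $\bN$ is constructed in \S\ref{sec:N}, and \S\ref{sec:qs} treats the quasi-smooth case. In \S\ref{sec:cy} we construct the virtual cycle for Calabi--Yau threefolds. In \S\ref{sec:micro} we prove an identity of cycles for Kronecker modules, from which the main theorem is deduced in \S\ref{sec:bps}.

\subsection*{Notation and conventions}
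The base ring $R$ is an algebraically closed field, or a complete discrete valuation ring with algebraically closed residue field. From \S\ref{sec:cy} on, $R=\CC$. We fix a smooth projective $R$-scheme $X$ with geometrically connected fibres and a very ample $\sO_X(1)$. Stability means Gieseker stability. Algebras are associative and unital. Chow groups have integer coefficients. For a family over an affine base $T$, we regard $H^0$ and $\RHom$ on $X_T$ as taking values in $\sO_T$-modules.

\section{Recollections on sheaves and Kronecker modules}\label{sec:rec}

\subsection{From sheaves to modules}
Fix a Hilbert polynomial $P$. On a geometric fibre of $X$, let $\sC$ be the abelian category of semistable sheaves all of whose stable factors have Hilbert polynomial $cP$ with $0<c\le1$. These factors form a bounded family \cite{Langer}.

Take $m\gg n\gg0$, and put $d=P(n)$ and $U=H^0(\sO_X(m-n))$. A \emph{Kronecker module} $V$ is a linear map $\rho\colon U\otimes V_0\to V_1$. A sheaf $G$ gives the module $\Gamma G$ with $V_0=H^0(G(n))$ and $V_1=H^0(G(m))$. We only consider modules with $\dim V_0:\dim V_1=P(n):P(m)$. The semistable ones form an abelian category of finite length, and ``subobject'' refers to this category or to $\sC$.

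We choose $n$ so that all objects of $\sC$ are $n$-regular. Then $\Gamma$ and $H^0(-(n))$ are exact and faithful on $\sC$. By \'Alvarez-C\'onsul--King \cite[\S3 and Thm.~4.1]{AK}, we can also arrange the following.
\begin{enumerate}[(a)]
\item $\Gamma$ is fully faithful on flat families of $n$-regular sheaves.
\item For a family of modules over $T$, the condition that it comes from a flat family of $n$-regular sheaves with a given Hilbert polynomial is represented by a locally closed subscheme of $T$.
\item $\Gamma$ takes stable objects of $\sC$ to stable modules.
\end{enumerate}
Statements (a) and (b) rest on cohomology and base change and on flattening stratifications, and hold over $R$.

\begin{lemma}\label{lem:sub}
For $G\in\sC$, every subobject of $\Gamma G$ is $\Gamma G'$ for a unique subobject $G'\subset G$.
\end{lemma}

\begin{proof}
By (c) and the Jordan--H\"older theorem, a simple subobject is isomorphic to $\Gamma E$ for a stable factor $E$ of $G$. By (a) it comes from an inclusion $E\subset G$. Now pass to $G/E$ and use induction.
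\end{proof}

\subsection{Localization}\label{ss:loc}
A matrix $\varphi$ with entries in $U$ gives a map $\rho(\varphi)\colon V_0^{\oplus a}\to V_1^{\oplus b}$. A module is semistable if and only if $\rho(\varphi)$ is invertible for some $\varphi$ \cite{DW}.

Adjoin the entries of an inverse of $\varphi$ to the Kronecker path algebra, and let $\Lambda=\Lambda_\varphi$ be the corner of the result at the vertex $0$. This is a finitely generated $R$-algebra. The functor $V\mapsto V_0$ identifies Kronecker modules with $\rho(\varphi)$ invertible with left $\Lambda$-modules.

Thus a homomorphism $\Lambda\to A$ is the same as a quotient $\rho\colon U\otimes A\to V_1$ of right $A$-modules with $\rho(\varphi)$ invertible. Such a $V_1$ is projective. Projective quotients lift along nilpotent extensions, so $\Lambda$ is formally smooth.

\subsection{Pairs}
A \emph{stable pair} is a semistable module $V$ with a vector $v\in V_0$ that lies in no proper subobject. Stable pairs with $\dim V_0=e$ have a smooth projective fine moduli scheme $H^\Kr_e$ \cite{EngelReineke}. Its open subset where $\rho(\varphi)$ is invertible parametrizes left ideals of codimension $e$ in $\Lambda$.

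Stable pairs $(G,v)$ with $G\in\sC$ and $v\in H^0(G(n))$ are defined in the same way. They are the pairs of \cite[\S5.4]{JS}. By Lemma \ref{lem:sub}, $(G,v)$ is stable if and only if $(\Gamma G,v)$ is.

\section{Complete stabilizer reduction}\label{sec:N}

\subsection{Limits of matrix algebras}
Let $\mathfrak{Alg}$ be the stack over $\ZZ$ of locally free algebras $A$ of rank $d^2$. It is the quotient of an affine scheme by $\mathrm{GL}_{d^2}$. Azumaya algebras form an open substack $B\mathrm{PGL}_d$.

\begin{definition}
Let $\fB_d$ be the blow-up of the closure of $B\mathrm{PGL}_d$ in $\mathfrak{Alg}$ along the first Fitting ideal of $A/[A,A]$.
\end{definition}

Here $[A,A]$ is the submodule spanned by commutators. The blow-up does not affect the Azumaya locus, where $A/[A,A]$ is a line bundle. The stack $\fB_d$ is integral and flat over $\ZZ$, with fibres of pure dimension $1-d^2$. We use the same symbol for its base change to $R$.

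\begin{lemma}\label{lem:B}
\begin{enumerate}
\item The sheaf $[A,A]$ on $\fB_d$ over $\ZZ$ is locally free of rank $d^2-1$.
\item For each geometric point $A$ of $\fB_d$ there is a $d$-dimensional left module $L_A$ such that the bimodules $A$ and $L_A\otimes L_A^\vee$ have the same composition factors.
\end{enumerate}
\end{lemma}

\begin{proof}
A module whose first nonzero Fitting ideal is invertible has projective dimension at most one \cite[Lem.~1]{Lipman}. This gives (1).

For (2), after extending the field we may write $A$ as the reduction of an order $A'\subset\Mat_d(K)$ over a discrete valuation ring with fraction field $K$. Choose an $A'$-stable lattice $L\subset K^d$. Then $A'$ and $\End(L)$ are lattices in the same bimodule, so their reductions have the same composition factors.
\end{proof}

\subsection{The reduction for Kronecker modules}
In $H^\Kr_{d^2}$ consider the closed subscheme where the left ideal of $\Lambda$ is two-sided. This condition says that evaluation at $v$ is an isomorphism $\End(V)\to V_0$, so it does not depend on $\varphi$. The quotient algebra defines a map from this subscheme to $\mathfrak{Alg}$. Let $N^\Kr$ be its base change to $\fB_d$.

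The scheme $N^\Kr$ is projective. On the chart defined by $\varphi$, a $T$-point consists of a map $T\to\fB_d$ and a surjection of algebras $\Lambda\otimes\sO_T\to A$. As $\Lambda$ is formally smooth, \emph{$N^\Kr$ is smooth over $\fB_d$}. Its Azumaya locus is the moduli space of stable modules with $\dim V_0=d$.

\subsection{The reduction for sheaves}

\begin{definition}
A $T$-point of $N$ consists of a map $T\to\fB_d$ with algebra $A$, a flat family of sheaves $\sF$ on $X_T$ with a right $A$-action, and a section $v\in H^0(\sF(n))$, such that:
\begin{enumerate}
\item on every geometric fibre, $\sF$ lies in $\sC$ and $(\sF,v)$ is a stable pair;
\item the map $A\to H^0(\sF(n))$, $a\mapsto va$, is an isomorphism.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:flat}
Suppose a finite-dimensional algebra $A$ acts on the right on $\sF\in\sC$, with $H^0(\sF(n))\cong A$. Then $L\mapsto\sF\otimes_AL$ is an exact functor from finite-dimensional modules to $\sC$, and $H^0((\sF\otimes_AL)(n))=L$.
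\end{lemma}

\begin{proof}
A presentation of $L$ shows that $\sF\otimes_AL$ lies in $\sC$ and gives the formula. Exactness follows because $H^0(-(n))$ is exact and faithful.
\end{proof}

\begin{proposition}\label{prop:closed}
The map $\Gamma\colon N\to N^\Kr$ is a closed immersion.
\end{proposition}

\begin{proof}
Let $Z\subset N^\Kr$ be the locally closed subscheme over which the universal module comes from a family $\sF$ of $n$-regular semistable sheaves with Hilbert polynomial $dP$. By (a), $A$ acts on $\sF$. So $N$ is the subfunctor of $Z$ where the fibres lie in $\sC$.

We claim that a fibre lies in $\sC$ if and only if, for every quotient module $L$ of $A$, the Hilbert polynomial of $\sF\otimes_AL$ is at most $(\dim L/d)P$. Necessity is Lemma \ref{lem:flat}. Conversely, a composition series of $A$ with factors $L_i$ filters $\sF$ by quotients of the sheaves $\sF\otimes_AL_i$. Their Hilbert polynomials add up to $dP$, so they equal $(\dim L_i/d)P$. The graded pieces are therefore semistable. Since $\dim L_i\le d$, they lie in $\sC$.

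The quotients $L$ are parametrized by a scheme proper over $Z$, and Hilbert polynomials are upper semicontinuous. Hence $N$ is open in $Z$.

It remains to show that $N$ is closed under specialization. Let $D$ be a discrete valuation ring with uniformizer $t$ and algebraically closed residue field. Let $V$ be the module of a $D$-point of $N^\Kr$ whose generic fibre comes from $N$. After extending $D$, Langton's theorem \cite[Thm.~2.B.1]{HL} extends the generic sheaf to a flat family $\sF_0$ with semistable closed fibre. A Jordan--H\"older filtration of the generic fibre specializes, so the closed fibre lies in $\sC$.

Choose $\varphi$ invertible on $V$ and $\varphi'$ invertible on $\Gamma\sF_0$. Passing to block diagonal multiples, we may assume they have the same size. The determinant of $\rho(\varphi)^{-1}\rho(\varphi')$ and its inverse are both integral. So $\varphi$ is invertible on both lattices.

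Rescale so that $V\subset\Gamma\sF_0$, and put $V^j=V+t^j\,\Gamma\sF_0$. These are $\Lambda_\varphi$-lattices, so $V^{j+1}/tV^j$ is a subobject of $V^j/tV^j$. By Lemma \ref{lem:sub} and induction, $V^{j+1}=\Gamma\sF_{j+1}$ for an elementary modification $\sF_{j+1}\subset\sF_j$ with closed fibre in $\sC$. For large $j$ we have $V^j=V$.
\end{proof}

\subsection{The derived structure}
By Lemma \ref{lem:flat} and the fibrewise criterion, the universal sheaf $\sF$ is flat over $A$. Local Koszul resolutions of the diagonal of $X$ then show that it is a perfect right $\sO_X\otimes A$-module. We write $\RHom_A$ and $\Ext_A$ for morphisms of such modules.

For a derived affine scheme $T$, let $\bN(T)$ be the space of triples consisting of a map $T\to\fB_d$, a perfect right $\sO_X\otimes A$-module $\sF$, and an equivalence $v\colon A\simeq R\Gamma(\sF(n))$, whose restriction to the classical truncation of $T$ is a point of $N$.

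\begin{theorem}\label{thm:N}
The functor $\bN$ is a derived scheme with projective truncation $N$, and commutes with base change. Its relative tangent complex is
\begin{equation}\label{eq:T}
\TT=\TT_{\bN/\fB_d}=\operatorname{cone}\bigl(\RHom_A(\sF,\sF)\to A\bigr).
\end{equation}
The Azumaya locus of $N$ is the moduli space of stable sheaves with Hilbert polynomial $P$. It equals $N$ if there are no strictly semistable sheaves. The derived scheme $\bN$ is independent of $n$.
\end{theorem}

\begin{proof}
Projectivity follows from Proposition \ref{prop:closed}, and base change is clear from the definition. Perfect modules satisfy descent, glue along square-zero extensions, and are determined by their restrictions to the Postnikov truncations of the base. Their deformations are governed by $\RHom_A(\sF,\sF)[1]$, and those of $v$ by $A$. This gives the perfect complex \eqref{eq:T}. Lurie's criterion \cite[App.~C]{TV} now shows that $\bN$ is representable.

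If $A=\End(L)$, then $\sF=E\otimes L^\vee$, and $v$ identifies $L$ with $H^0(E(n))$. By Burnside's theorem and Lemma \ref{lem:sub}, the pair is stable exactly when $E$ is. This identifies the Azumaya locus. At an arbitrary geometric point, $\sF\otimes_AL_A$ is semistable with Hilbert polynomial $P$. If it is stable, then $L_A$ is simple, and so $A=\End(L_A)$.

Let $n'$ be another choice, with $d'=P(n')$. Let $\fB'$ be the stack of points $A$ of $\fB_d$ together with a projective generator $V'$ of right $A$-modules, of rank $dd'$ over the base. It is smooth over $\fB_d$, so over $\ZZ$ its Azumaya locus is schematically dense. The module $A/[A,A]$ is Morita invariant. Therefore $A'=\End_A(V')$ defines a map $\fB'\to\fB_{d'}$, and the definition of $\fB'$ is symmetric in $d$ and $d'$.

Stability of the pair means that $\Lambda\to A$ is onto. Equivalently, all subobjects of the sheaves $\sF\otimes_AL$ come from submodules of $L$, which is a Morita invariant condition. Moreover $H^0(\sF(n'))$ is a projective generator, since tensoring with it is exact and faithful. Hence $\bN$ is also the moduli space of $(A,V',\sF)$ with equivalences $A\simeq R\Gamma(\sF(n))$ and $V'\simeq R\Gamma(\sF(n'))$. This description is symmetric in $n$ and $n'$.
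\end{proof}

For a numerical class $\alpha$ with Hilbert polynomial $P$, let $N_\alpha\subset N$ be the open and closed subscheme where $\sF$ has class $d\alpha$. By Lemma \ref{lem:B}, this is where $\sF\otimes_AL_A$ has class $\alpha$.

\section{The quasi-smooth case}\label{sec:qs}

\begin{theorem}\label{thm:qs}
Suppose that $\Ext^i(E,E')=0$ for all $i\ge3$ and all $E,E'\in\sC$, on every geometric fibre. Then $\bN\to\fB_d$ is quasi-smooth. Over a field, it defines a class
\[
[N_\alpha]^\vir\in A_{1-\chi(\alpha,\alpha)}(N_\alpha),
\]
independent of $n$, which restricts to the usual virtual class on the stable locus. Over a discrete valuation ring, the class of the generic fibre of $N$ specializes to the class of its closed fibre.
\end{theorem}

\begin{proof}
At a geometric point, filter the bimodule $A$ by simple bimodules $L'\otimes L^\vee$. This filters $\RHom_A(\sF,\sF)$ by the complexes
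\[
\RHom_X(\sF\otimes_AL,\ \sF\otimes_AL').
\]
So its cohomology lies in degrees $0,1,2$. Its Euler characteristic is $\chi(\alpha,\alpha)$ by Lemma \ref{lem:B}(2). The map $\Hom_A(\sF,\sF)\to A$ is injective. Hence $\TT$ has amplitude $[0,1]$ and rank $d^2-\chi(\alpha,\alpha)$.

Define $[N]^\vir$ as the virtual pullback \cite{BF,Manolache} of the fundamental cycle of $\fB_d$. Virtual pullback is functorial, so this is also the virtual pullback of the fundamental cycle of the stack $\fB'$ above. It is thus independent of $n$. Over the Azumaya locus it is the usual construction from the Quot scheme modulo $\mathrm{PGL}_d$. Finally, virtual pullback commutes with Gysin maps, and the fundamental cycle of $\fB_d$ restricts to those of its fibres by flatness.
\end{proof}

The hypothesis is automatic on surfaces. It also holds for sheaves of positive dimension on a Fano threefold. Indeed, let $G$ be the image of a nonzero map $E'\to E\otimes K_X$. Then $G$ is a quotient of $E'$, while $G\otimes K_X^{-1}$ is a subsheaf of $E$ with strictly larger reduced Hilbert polynomial. This contradicts semistability.

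Consequently, integrating Chern classes of perfect complexes on $N$, such as those built from the universal sheaf, gives integers that are constant in families of equal or mixed characteristic.

\begin{remark}
On a surface with $p_g>0$ one usually fixes the determinant. If the rank of $\sF$ is invertible in $R$, the trace $\Ext^2_A(\sF,\sF)\to H^2(\sO_X)$ is onto. The derived fibres of $\det\sF$ are then again quasi-smooth over $\fB_d$.
\end{remark}

\section{Calabi--Yau threefolds}\label{sec:cy}

From now on $X$ is a complex threefold with $K_X\cong\sO_X$ and $H^1(\sO_X)=0$. We assume that the polarization is \emph{generic}: $\chi(E,E')=0$ for all semistable $E,E'$ with Hilbert polynomials proportional to $P$.

Let $M^\Kr$ be the projective moduli space of semistable modules with $\dim V_0=d$. Fix an embedding $M^\Kr\subset\PP$ in a projective space. Let $M\subset M^\Kr$ be the closed subset of points that come from sheaves. It is the disjoint union of closed subsets $M_\alpha$. On the chart defined by $\varphi$, the space $M^\Kr$ is the quotient of the smooth variety $\Rep_d(\Lambda)$ by $\mathrm{GL}_d$. Its functions are generated by the traces $\tr w$ with $w\in\Lambda$ \cite{LP}.

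\subsection{An extension of the cotangent bundle}
The scheme $N^\Kr$ is smooth over $\fB_d$, so it is reduced and its Azumaya locus is dense. The identification of this locus with the stable locus extends to a morphism
\[
\pi\colon N^\Kr\to M^\Kr .
\]
It pulls $\tr w$ back to $1/d$ times the trace of left multiplication by $w$ on $A$. It sends $N_\alpha$ into $M_\alpha$.

For an $A$-bimodule $G$, a derivation $\Lambda\to G$ is a lift of the Kronecker module to the square-zero extension $A\oplus G$. Thus $\Der(\Lambda,G)=\Hom_A(\ker\rho,V_1\otimes_AG)$, independently of $\varphi$. We obtain a vector bundle on $N^\Kr$ and a map
\[
\sD=\Der(\Lambda,A^\vee)^\vee=\Omega^1_\Lambda\otimes_{\Lambda^e}A,
\qquad b\colon\sD\to A,\quad \dd w\otimes a\mapsto[w,a].
\]
The image of $b$ is $[A,A]$, which is locally free by Lemma \ref{lem:B}. Hence
\[
\sE=\ker b
\]
is a subbundle of $\sD$. On the Azumaya locus, the trace pairing identifies $\sE$ with the cotangent bundle and $\dd w\otimes1$ with $\dd(\tr w)$. In particular $\operatorname{rk}\sE=\dim N^\Kr$.

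The sections $\dd w\otimes1$ of $\sE$ are regular on the whole chart. So pullback of forms on the Azumaya locus extends to a homomorphism
\[
\Phi\colon\pi^*\Omega_\PP\to\sE .
\]

\subsection{The obstruction cone}
Let $T\to N$ be a map from an affine scheme. The functor $\Gamma$ gives a morphism
\[
\RHom_A(\sF,\sF\otimes_AA^\vee)\longrightarrow[A^\vee\to\sD^\vee].
\]
The target computes the Hochschild cohomology of $\Lambda$ with values in $A^\vee$. By Serre duality, the dual of the source is $\RHom_A(\sF,\sF)[3]$. (The pairing is given by composition and trace. It is perfect by the filtration used in Theorem \ref{thm:qs}.) Dualizing gives a natural map
\[
\sigma\colon\ker(b_T\colon\sD_T\to A_T)\longrightarrow\Ext^2_A(\sF_T,\sF_T)=H^1(\TT|_T).
\]

The derived structure embeds the intrinsic normal cone of $N$ over $\fB_d$ as a closed substack of $h^1/h^0(\TT|_N)$ \cite{BF}.

\begin{definition}
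The \emph{obstruction cone} $C\subset\sD|_N$ is the closed subscheme of those $\xi$ for which $b(\xi)=0$ and $\sigma(\xi)$ lies in the intrinsic normal cone.
\end{definition}

At a degenerate algebra the kernel of $b$ on the fibre can be larger than the fibre of $\sE$. So the following statement is not formal.

\begin{theorem}\label{thm:cycle}
The cone $C$ is contained in $\sE|_N$ and has pure dimension $\operatorname{rk}\sE$. It therefore defines a cycle
\[
[N]^\vir=0_\sE^![C]\in A_0(N).
\]
\end{theorem}

On the stable locus this is Behrend's description of the Donaldson--Thomas class by a cone in the cotangent bundle of a smooth ambient space \cite{Behrend}. The theorem will follow from a local description of $C$.

\subsection{Potentials}\label{ss:pot}
We treat $N$ and the spaces of pairs together. A \emph{test space} is one of the following projective schemes $Y$, each equipped with a map $\pi\colon Y\to M^\Kr$, a bundle $\sE_Y$ of rank $\dim Y$, and a homomorphism $\Phi\colon\pi^*\Omega_\PP\to\sE_Y$.
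\begin{enumerate}
\item The scheme $N^\Kr$, with the data above.
\item A product $H^\Kr_{e_1}\times\dots\times H^\Kr_{e_r}$, where $e_i>0$ and $k(e_1+\dots+e_r)=d$ for an integer $k$. Here $\pi$ sends $(V^i,v_i)_i$ to $(\bigoplus_iV^i)^{\oplus k}$, the bundle $\sE_Y$ is the cotangent bundle, and $\Phi$ is pullback of forms.
\end{enumerate}
In both cases $Y^{\mathrm{sh}}\subset Y$ denotes the closed subscheme coming from sheaves.

Fix a closed point $z\in M^\Kr$. Put $\hat\sO=\hat\sO_{\PP,z}$, and denote base change to $\hat\PP=\Spec\hat\sO$ by a hat. For $f\in\hat\sO$, let $Z_Y(f)\subset\hat Y$ be the zero scheme of $\Phi(\dd f)$. This section embeds the normal cone of $Z_Y(f)$ as a closed subscheme
\[
C_Y(f)\subset\hat\sE_Y .
\]

Let $z$ correspond to $\bigoplus S_i^{\oplus m_i}$, where the $S_i$ are distinct simple $\Lambda$-modules of dimensions $d_i$. Let $\hat\Lambda$ be the completion of $\Lambda$ at their common annihilator. By formal smoothness, $\hat\Lambda$ is Morita equivalent to the completed path algebra of a quiver $Q'$. More precisely, it contains $\prod\Mat_{d_i}(\CC)$, and the path algebra is $\iota\hat\Lambda\iota$, where $\iota$ is a sum of rank one idempotents, one from each factor. The quiver $Q'$ is symmetric, because the Kronecker Euler form is symmetric on proportional dimension vectors.

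A formal potential $w$ on $Q'$ gives a formal function $\tr w$ on $M^\Kr$ at $z$. The differentials of these functions span the cotangent space at $z$. Suppose $f\in\hat\sO$ lifts $\tr w$. Under Morita equivalence, the components of $\dd w\otimes1$ are the images of the cyclic derivatives $\partial w$. Therefore
\begin{equation}\label{eq:zero}
Z_Y(f)\text{ is the locus where all the }\partial w\text{ act by zero.}
\end{equation}
For test spaces of the second kind this uses $\pi^*\tr w=k\sum_i\tr_{V^i}w$. Since $\hat Y$ is proper over $\hat\PP$, such equalities of closed subschemes may be checked on Artinian points.

\subsection{Local structure of the obstruction cone}

\begin{proposition}\label{prop:darboux}
For every closed point $z\in M$ there is $f\in\hat\sO$ such that $Z_Y(f)=\hat{Y^{\mathrm{sh}}}$ for all test spaces $Y$, and $\hat C=C_{N^\Kr}(f)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the potential.} Write $S_i=\Gamma E_i$ and $E=\bigoplus E_i$. We recall the standard Ext-quiver model \cite{Polishchuk,Toda}, keeping track of Serre duality.

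Let $B$ be the Dolbeault endomorphism algebra of a sum of locally free resolutions of the $E_i$. It has the pairing given by integrating the trace against a holomorphic volume form. Choose cocycle representatives $B_0\subset B$ for $\Ext^*(E,E)$ that include the identities of the summands. Let $p$ be the projection onto $B_0$ that is orthogonal for the pairing.

Hodge theory gives a homotopy $h$ that is self-adjoint for the pairing. Replace it by $(1-p)h(1-p)$, and then by $h\,\dd\,h$. It is now a self-adjoint homotopy between $1$ and $p$, with $hp=ph=h^2=0$.

Homotopy transfer gives a strictly unital cyclic $A_\infty$-structure on $B_0$ and a quasi-isomorphism $B_0\to B$. The higher components of this morphism take values in the image of $h$, which is isotropic and orthogonal to $B_0$.

Let $Q$ be the Ext-quiver of $E$, with arrows $x$. Cyclicity gives a formal potential $W(x)$ for which the Maurer--Cartan equation is $\partial W=0$. Twisting the differential identifies finite-dimensional modules over the completed Jacobi algebra $J$ with the sheaves in $\sC$ whose stable factors are among the $E_i$.

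By Lemma \ref{lem:sub}, the functor $\Gamma$ on this category corresponds to a surjection $\iota\hat\Lambda\iota\to J$. Choose the arrows of $Q'$ to consist of lifts of the arrows $x$ and of further arrows $y$ in the kernel. Genericity and Serre duality make $Q$ symmetric. Since $Q'$ is symmetric too, there is a nondegenerate quadratic potential $q(y)$. Put
\[
w=W(x)+q(y),
\]
and let $f$ lift $\tr w$. The derivatives $\partial w$ generate the kernel of the surjection as a closed ideal.

A family over an Artinian base comes from sheaves exactly when its underlying finite-dimensional module does. Indeed, the actions carry over by full faithfulness, and flatness follows as in Lemma \ref{lem:flat}. The first assertion now follows from \eqref{eq:zero}.

\emph{Step 2: the map $\sigma$.} Take an Artinian point of $\hat N$, and regard $A$ as a finite-dimensional $\CC$-algebra. For a bimodule $G$, the complex $\RHom_A(\sF,\sF\otimes_AG)$ is the tensor product of $B_0$ and $\iota G\iota$ over the vertex idempotents, with differential twisted by $x$. Its three differentials are the commutator with $x$, the Hessian of $W$, and $\xi\mapsto\sum[x,\xi]$.

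By the orthogonality in Step 1, the higher components of $B_0\to B$ do not contribute to the trace pairing. So Serre duality between the complexes for $G=A$ and $G=A^\vee$ is induced by the constant pairing on $B_0$.

The group $\ker b_T$ is the Hochschild homology $H_1(\Lambda,A)$. By Morita invariance it consists of tuples $(\xi,\eta)$, dual to the arrows $(x,y)$, with $\sum[x,\xi]=0$; recall that $y=0$ in $A$. Classes in $\Ext^1_A(\sF,\sF\otimes_AA^\vee)$ are lifts of $\sF$ to $A\oplus A^\vee$, and $\Gamma$ sends the lift $\delta x$ to $(\delta x,0)$. Dualizing, we find that $\sigma(\xi,\eta)$ is, up to sign, the cohomology class of $\xi$.

\emph{Step 3: the cone.} Work in the formal neighbourhood of a closed point of $\hat N$. A nearby point of $N^\Kr$ consists of a point $A$ of $\fB_d$, a homomorphism $\prod\Mat_{d_i}(\CC)\to A$, and values of the arrows. The locus $\{y=0\}$ is therefore formally smooth over $\fB_d$. Inside it, $N$ is cut out by the ideal $I$ of the section $\partial W$.

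The obstruction to extending $\sF$ modulo $I^2$ is the curvature of the twisted differential. This is the class of $\partial W$ modulo $I^2$. So the intrinsic normal cone consists of the classes of points of the normal cone $C_W$ of $I$, embedded by $\partial W$.

The cone $C_W$ is invariant under translation by the image of the Hessian \cite[Lem.~3.2]{BF}, that is, by coboundaries. By Step 2, $C$ therefore consists of the $(\xi,\eta)$ with $\xi\in C_W$ and $\eta$ arbitrary. This is the normal cone of the zero scheme of $(\partial W,\partial q)$, which is $C_{N^\Kr}(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cycle}]
Both assertions may be checked after completing at each closed point of $M$. There $C$ is the normal cone of the zero scheme of a section of $\sE$, on a scheme of pure dimension $\operatorname{rk}\sE$.
\end{proof}

\section{Cycles in the cotangent bundle}\label{sec:micro}

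This section concerns only Kronecker modules. Put $a=\dim\PP$. For a test space $Y$, the map $\Phi$ is a local complete intersection morphism between the total spaces of two vector bundles. So a cycle $Z$ of dimension $\dim Y$ on $\sE_Y$ gives an $a$-dimensional class
\[
\Psi_Y(Z)=\pi_*\Phi^![Z],
\]
supported on the closed subset $\pi(\Phi^{-1}Z)\subset T^*\PP$. By functoriality of Gysin maps,
\begin{equation}\label{eq:degree}
0^!_{T^*\PP}\,\Psi_Y(Z)=\pi_*\,0^!_{\sE_Y}[Z].
\end{equation}
If the support has dimension at most $a$, then $\Psi_Y(Z)$ is a well-defined cycle.

We use the same construction over $\hat\PP$. There dimensions are taken as in \cite[\S20.1]{Fulton}, normalized by $\dim\hat\PP=a$, and differentials are continuous on $\hat\sO$.

\subsection{Supports}
For $f\in\hat\sO$, let $G_Y(f)\subset\hat\sE_Y\times\mathbb A^1$ be the closure of
\[
\{(\xi,\epsilon):\ \epsilon\xi=\Phi(\dd f),\ \epsilon\ne0\}.
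\]
Its fibre over $\epsilon=0$ is $C_Y(f)$ \cite[Rem.~5.1.1]{Fulton}. These definitions also make sense for any smooth variety $Y$ over $\PP$, with $\sE_Y=\Omega_Y$.

\begin{lemma}\label{lem:isotropic}
Let $Y$ be a smooth variety over $\PP$ with $\sE_Y=\Omega_Y$. The tautological one-form $\lambda$ vanishes at the generic point of every integral subscheme of $C_Y(f)$.
\end{lemma}

\begin{proof}
Choose a prime divisor $D$ on a normal modification of $G_Y(f)$ that dominates the given subscheme. Let $t$ be a uniformizer along $D$, and let $\epsilon$ vanish to order $e\ge1$ there.

We have $\epsilon\lambda=\dd f$, so $f$ is a constant $c$ on $D$. If $f-c$ has order $j$, then $\dd f$ has order exactly $j-1$, since the characteristic is zero. Thus $f-c=t^{e+1}u$ with $u$ regular. It follows that $\lambda\in\sO\,\dd t+t\,\Omega$, so $\lambda$ restricts to zero on $D$.
\end{proof}

\begin{lemma}\label{lem:support}
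For each test space $Y$, the set $\pi(\Phi^{-1}C_Y(f))$ has dimension at most $a$. For $Y=N^\Kr$ it is contained in the corresponding set for $\Rep_d(\Lambda)$.
\end{lemma}

\begin{proof}
Suppose $Y$ is as in Lemma \ref{lem:isotropic}. The tautological forms of $T^*\PP$ and $T^*Y$ have the same pullback to $\pi^*\Omega_\PP$. By that lemma and generic smoothness, the set in question is isotropic, so it has dimension at most $a$. It remains to prove the containment.

Suppose $\Phi(\xi)\in C_{N^\Kr}(f)$. The Azumaya locus is dense in $N^\Kr$. So there are a discrete valuation ring $D$, a $D$-point of $\hat{N^\Kr}$ that is generically Azumaya, and a nonzero $\epsilon\in\mathfrak m_D$, such that $\Phi(\dd f)/\epsilon$ is integral with reduction $\Phi(\xi)$.

After extending $D$, the order $A$ is contained in $\Mat_d(D)$. This gives a $D$-point of $\Rep_d(\Lambda)$ over the same $D$-point of $\hat\PP$. Consider the map
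\[
\Omega^1_\Lambda\otimes_{\Lambda^e}A\longrightarrow\Omega^1_\Lambda\otimes_{\Lambda^e}\Mat_d(D)=\Omega_{\Rep_d(\Lambda)}\otimes D .
\]
It sends $\dd w\otimes1$ to $\dd(\tr w)$, so it carries $\Phi$ to pullback of forms. Hence $\pi^*\dd f/\epsilon$ is integral on $\Rep_d(\Lambda)$, with reduction $\pi^*\xi$. This says that $\pi^*\xi\in C_{\Rep_d(\Lambda)}(f)$.
\end{proof}

Taking $f=0$, we see that the zero section of $\sE_Y$ gives a cycle $\Psi_Y(0)$ on $T^*\PP$.

\begin{proposition}\label{prop:limit}
For each test space $Y$ and each $f\in\hat\sO$, there is an equality of cycles on $T^*\hat\PP$
\[
\Psi_Y(C_Y(f))=\lim_{\epsilon\to0}\ \bigl(\hat{\Psi_Y(0)}+\dd f/\epsilon\bigr),
\]
where addition denotes translation in the fibres.
\end{proposition}

\begin{proof}
Apply $\pi_*\Phi^!$ to $G_Y(f)$. Over $\epsilon\ne0$ the result is the family of translates on the right. By Lemma \ref{lem:support}, its support over $\epsilon=0$ has dimension at most $a$. So it is an $(a+1)$-cycle with no vertical component, namely the closure of that family. Restriction to $\epsilon=0$ commutes with $\Phi^!$ and $\pi_*$.
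\end{proof}

\subsection{A universal identity}
Consider a power series $1+\sum_\beta Z^\beta q^\beta$ over a monoid equipped with an additive degree $|\beta|>0$. Define numbers $\omega^\beta$ by
\begin{equation}\label{eq:product}
1+\sum_\beta Z^\beta q^\beta=\prod_\beta\bigl(1-(-1)^{|\beta|}q^\beta\bigr)^{|\beta|\,\omega^\beta}.
\end{equation}
Taking logarithms and applying M\"obius inversion gives, for $|\beta|=d$,
\begin{equation}\label{eq:moebius}
\omega^\beta=\sum_{k(\beta_1+\dots+\beta_r)=\beta}c_{k,r}\,Z^{\beta_1}\cdots Z^{\beta_r},
\qquad c_{k,r}=\frac{(-1)^{r+d/k}\,\mu(k)}{k\,r\,d}.
\end{equation}
For a test space $Y$ of the second kind, put $c_Y=c_{k,r}$.

\begin{proposition}\label{prop:identity}
As cycles on $T^*\PP$,
\[
\Psi_{N^\Kr}(0)=\sum_Yc_Y\,\Psi_Y(0),
\]
where the sum is over the test spaces of the second kind.
\end{proposition}

\begin{proof}
Let $\Sigma\subset T^*\PP$ be the set of $(z,\xi)$ such that $\xi$ pulls back to zero at some point of $\Rep_d(\Lambda)$ over $z$. It is closed, being the image of a closed invariant set under a good quotient. By the proof of Lemma \ref{lem:support}, it has dimension at most $a$ and contains the support of $\Psi_{N^\Kr}(0)$. It also contains the supports of the other cycles: if $\dd(\tr w)$ vanishes at several modules, it vanishes at their direct sums.

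The defining condition can be tested at the semisimple point over $z$. So the fibre $\Sigma_z$ is a linear space. In the notation of \S\ref{ss:pot}, it consists of the covectors $\dd f(z)$, where $f$ lifts $\tr w$ and $w$ is a potential on $Q'$ without linear term. As $Q'$ is symmetric, the potentials with nondegenerate quadratic part give a dense subset of $\Sigma_z$.

Let $\Sigma'$ be an $a$-dimensional component of $\Sigma$. Since the fibres $\Sigma_z$ are irreducible, we can choose $z$ and such a nondegenerate $w$ so that $(z,\dd f(z))$ lies on $\Sigma'$ and on no other component.

The derivatives $\partial w$ generate the ideal of all arrows. Thus the only critical points of $\tr w$ form the closed orbit over $z$, and the graph of $\dd f$ meets $\hat\Sigma$ only at $(z,\dd f(z))$. Its intersection number with $\Sigma'$ is positive. It is therefore enough to show that both sides of the proposition have the same intersection number with this graph.

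The intersection number with $\Psi_Y(0)$ is the degree of the localized Euler class of the section $\Phi(\dd f)$ of $\sE_Y$. By \eqref{eq:zero}, the zero scheme is the locus where $\hat\Lambda$ acts through $\prod\Mat_{d_i}(\CC)$.

For $Y=N^\Kr$, this product must surject onto an algebra of dimension $(\sum m_id_i)^2$. That is impossible unless $z$ is stable, in which case the zero scheme is one reduced point. So the number is $1$ if $z$ is stable and $0$ otherwise.

For stable pairs with underlying module $\bigoplus S_i^{\oplus l_i}$, the zero scheme is $\prod_i\mathrm{Gr}(l_i,d_i)$. It is a smooth critical locus, so its excess bundle is its cotangent bundle. Its contribution is
\[
Z^l=\prod_i(-1)^{l_i(d_i-l_i)}\binom{d_i}{l_i},
\qquad\text{and}\qquad
\sum_lZ^lq^l=\prod_i\bigl(1-(-1)^{d_i}q_i\bigr)^{d_i}.
\]
Put $|l|=\sum l_id_i$. By \eqref{eq:moebius}, the total for the right-hand side of the proposition is the exponent $\omega^{(m_i)}$ of this series. By \eqref{eq:product}, it is $1$ if $(m_i)$ is a basis vector and $0$ otherwise. This agrees with the number found for $N^\Kr$.
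\end{proof}

\section{BPS invariants}\label{sec:bps}

\subsection{The invariants of Joyce and Song}
Let $H_\beta$ be the projective scheme of stable pairs of class $\beta$, and let $\PI^\beta=\chi(H_\beta,\nu)$ be its Euler characteristic weighted by the Behrend function. Put $|\beta|=\chi(\beta(n))$. For a generic polarization and $n\gg0$, Joyce and Song prove that
\[
1+\sum_\beta\PI^\beta q^\beta=\exp\Bigl(-\sum_\beta(-1)^{|\beta|}\,|\beta|\,\DT^\beta q^\beta\Bigr)
\]
\cite[Thm.~5.27 and Prop.~5.29]{JS}. Here $\beta$ runs over classes with Hilbert polynomial proportional to $P$, and we use the formula modulo terms with $|\beta|>d$. By \eqref{eq:bps}, this is \eqref{eq:product} with $Z=\PI$ and $\omega=\BPS$.

We also recall Behrend's formula \cite[\S\S1.1, 4.1]{Behrend}. Let $Z$ be a projective subscheme of a smooth variety $Y$. Let the components of its normal cone have multiplicities $n_j$ and images $Z_j\subset Z$. Then
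\begin{equation}\label{eq:behrend}
\chi(Z,\nu)=\deg0^![\mathcal L_Z],\qquad\text{where }\ \mathcal L_Z=\sum_jn_j\,[T^*_{Z_j}Y].
\end{equation}

\subsection{The comparison}

\begin{theorem}\label{thm:bps}
For every class $\alpha$ with Hilbert polynomial $P$,
\[
\deg\,[N_\alpha]^\vir=\BPS^\alpha .
\]
\end{theorem}

\begin{proof}
Fix a closed point $z\in M$ and choose $f$ as in Proposition \ref{prop:darboux}. Let $Y$ be a test space of the second kind. Then $C_Y(f)$ is the base change of the normal cone of $Y^{\mathrm{sh}}$. By Lemma \ref{lem:isotropic} its components are conic Lagrangians, so each is the conormal variety of its image. Hence $[C_Y(f)]$ is the base change of $\mathcal L_{Y^{\mathrm{sh}}}$. For $N^\Kr$ we have $C_{N^\Kr}(f)=\hat C$.

Translate the identity of Proposition \ref{prop:identity} by $\dd f/\epsilon$ and let $\epsilon$ tend to zero. By Proposition \ref{prop:limit}, the equality
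\begin{equation}\label{eq:final}
\Psi_{N^\Kr}(C)=\sum_Yc_Y\,\Psi_Y(\mathcal L_{Y^{\mathrm{sh}}})
\end{equation}
holds after completion at $z$. All its terms are cycles by Lemma \ref{lem:support}, and they are supported over $M$. Since $z$ was arbitrary, \eqref{eq:final} holds on $T^*\PP$.

Take the part of \eqref{eq:final} over $M_\alpha$ and intersect it with the zero section. By \eqref{eq:degree}, \eqref{eq:behrend} and the multiplicativity of the Behrend function,
\[
\deg\,[N_\alpha]^\vir=\sum_{k(\beta_1+\dots+\beta_r)=\alpha}c_{k,r}\,\PI^{\beta_1}\cdots\PI^{\beta_r}.
\]
By \eqref{eq:moebius}, the right-hand side is $\BPS^\alpha$.
\end{proof}

A nonzero BPS invariant does not force a stable sheaf to exist, as zero-dimensional sheaves show. The theorem gives the following substitute.

\begin{corollary}
The number $\BPS^\alpha$ is an integer. If it is nonzero, there is a polystable sheaf $\bigoplus E_i^{\oplus m_i}$ of class $\alpha$ such that the completed Jacobi algebra of the collection $(E_i)$ has a quotient algebra of dimension $(\sum m_i)^2$.
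\end{corollary}

\begin{proof}
The first assertion holds because $N_\alpha$ is a projective scheme and its virtual cycle is integral. If $\BPS^\alpha\ne0$, then $N_\alpha$ has a closed point. At such a point the Jacobi algebra surjects onto $\iota A\iota$. By Lemma \ref{lem:B}(2), this algebra has dimension $(\dim\iota L_A)^2=(\sum m_i)^2$.
\end{proof}

\end{document}
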